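\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\env}[1]{\underline{#1}}
\newcommand{\pr}{\operatorname{pr}}

\title{A sharp Shannon theorem for locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{60J50, 60G50, 22D05.}

\begin{document}

\begin{abstract}
We prove the almost sure Shannon-McMillan-Breiman theorem for spread-out random walks on locally compact groups, under a finite entropy condition which is both necessary and sufficient. This answers a question of Derriennic and strengthens a theorem of Forghani and Tiozzo, who computed the lower limit for measures of bounded density. The main step is a Shannon theorem at unit scale, valid for singular measures as well. We also remove the entropy and moment hypotheses from the ray and strip criteria, and give an application to groups of isometries of hyperbolic spaces.
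\end{abstract}

\maketitle

\section{Introduction}

Entropy is the main tool for identifying the \emph{Poisson boundary} of a random walk on a group. Let $G$ be a locally compact second countable group with left Haar measure $m$, let $\mu$ be a Borel probability measure on $G$, and let
$$x_n := g_1 g_2 \cdots g_n$$
be the random walk with independent increments $g_i$ of law $\mu$. We write $(\partial G,\nu)$ for its Poisson boundary and $h(\nu)$ for the Furstenberg entropy of this boundary. If $G$ is countable and $\mu$ has finite Shannon entropy, a theorem of Derriennic \cite{De80} and Kaimanovich-Vershik \cite{KV} says that
\begin{equation}\label{E:discrete}
-\frac1n\log\mu^{*n}(x_n)\to h(\nu)
\end{equation}
almost surely and in $L^1$. Kaimanovich's ray and strip criteria \cite{Ka} rest on a conditional form of this fact.

In 1986, Derriennic (\cite{De}, page 278) raised the problem of extending \eqref{E:discrete} to locally compact groups. The role of $\mu^{*n}(x_n)$ is then played by $\rho_n(x_n)$, where $\rho_n$ is the density of the absolutely continuous part of $\mu^{*n}$. This makes sense whenever $\mu$ is \emph{spread-out}, that is, whenever some $\mu^{*n}$ is not singular with respect to $m$. We say that the differential entropy $H_n=-\EE\log\rho_n(x_n)$ is \emph{finite} if $\mu^{*n}\ll m$ and $\log\rho_n(x_n)$ is integrable.

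To our knowledge, the best result so far is the weak Shannon theorem of Forghani-Tiozzo (\cite{FT}, Theorem 1.1): if $\mu$ has a bounded density and every $H_n$ is finite, then
$$\liminf_n\left(-\frac1n\log\rho_n(x_n)\right)=h(\nu)\qquad\text{almost surely.}$$
In this paper we show that the limit exists, and we determine exactly the measures for which there is a finite almost sure limit.

\subsection{Shannon-McMillan-Breiman theorem}

Fix a compact symmetric neighbourhood $K$ of the identity, and normalize $m$ so that $m(K)=1$. We define the \emph{two-sided entropy} and the \emph{concentration} of $\mu$ as
$$\HH(\mu):=\int_G\log\frac{m(KgK)}{\mu(KgK)}\,d\mu(g),\qquad \DD(\mu):=\int_G\log^+\frac{\mu(Kg)}{m(Kg)}\,d\mu(g).$$
Both lie in $[0,+\infty]$, and whether they are finite does not depend on $K$. If $G$ is unimodular, then $\DD(\mu)=0$. If $G$ is discrete and $K=\{e\}$, then $\HH(\mu)$ is the Shannon entropy.

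\begin{theorem}[Shannon-McMillan-Breiman theorem]\label{T:main}
Let $\mu$ be a spread-out probability measure on a locally compact second countable group $G$. Then $-\frac1n\log\rho_n(x_n)$ converges almost surely to a finite limit if and only if $\HH(\mu)$ and $\DD(\mu)$ are finite. More precisely:
\begin{enumerate}
\item if $\HH(\mu)<\infty$ and $\DD(\mu)<\infty$, then $h(\nu)<\infty$ and almost surely
$$\lim_{n\to\infty}\left(-\frac1n\log\rho_n(x_n)\right)=h(\nu);$$
\item if $\HH(\mu)<\infty$ and $\DD(\mu)=\infty$, then the sequence converges to $h(\nu)<\infty$ in probability, but its lower limit is $-\infty$ almost surely;
\item if $\HH(\mu)=\infty$, then its upper limit is $+\infty$ almost surely.
\end{enumerate}
\end{theorem}

In terms of differential entropy, we get the following answer to Derriennic's question. No bound on the density is required.

\begin{corollary}\label{C:main}
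Suppose that $H_k$ and $H_{k+1}$ are finite for some $k\geq1$. Then $-\frac1n\log\rho_n(x_n)\to h(\nu)$ almost surely and in $L^1$.
\end{corollary}

In particular, it is enough that $H_1$ and $H_2$ be finite. In contrast with the discrete case, finiteness of $H_1$ alone is not enough, even for a bounded density on the group of motions of the plane (Example \ref{X:plane}).

Theorem \ref{T:main} is deduced from a statement which needs no regularity of the measure.

\begin{theorem}[Shannon theorem at unit scale]\label{T:unit}
Let $\mu$ be any Borel probability measure on $G$ with $\HH(\mu)<\infty$. There is a constant $h_G(\mu)\in[0,\infty)$, independent of $K$, such that
$$-\frac1n\log\mu^{*n}(x_nK)\to h_G(\mu)$$
almost surely and in $L^1$. If $\mu$ is spread-out, then $h_G(\mu)=h(\nu)$.
\end{theorem}

When $\mu$ is not spread-out, we do not identify $h_G(\mu)$ with the entropy of a boundary. We only show that it is at most the asymptotic entropy of the walk (Proposition \ref{P:tail}). The inequality can be strict: for the simple random walk on a nonabelian free subgroup of $G=SO(3)$ one has $h_G(\mu)=0$.

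\subsection{Geometric criteria for the Poisson boundary}

The ray and strip criteria were proved in \cite{Ka} for countable groups assuming finite entropy, and in (\cite{FT}, Theorems 1.2 and 1.3) for locally compact groups assuming a finite first moment. We show that neither assumption is needed.

Following \cite{FT}, a Borel metric on $G$ is \emph{temperate} if, for some $c>0$, all balls of radius $R$ have Haar measure at most $ce^{cR}$. Given a $\mu$-boundary $(B,\lambda)$, we denote by $x_\infty^\lambda\in B$ the boundary point of the sample path.

\begin{theorem}[Ray approximation]\label{T:ray}
Let $\mu$ be a spread-out probability measure on $G$, let $d$ be a temperate metric, and let $(B,\lambda)$ be a $\mu$-boundary. If there are measurable maps $\pi_n:B\to G$ such that
$$\frac1n\, d\big(x_n,\pi_n(x_\infty^\lambda)\big)\to0$$
in probability, then $(B,\lambda)$ is the Poisson boundary of $(G,\mu)$.
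\end{theorem}

A \emph{gauge} is an increasing sequence $(\g_t)_{t\geq1}$ of Borel sets with union $G$, and we put $|g|:=\min\{t: g\in\g_t\}$. Let $\check\mu$ be the law of $g_1^{-1}$.

\begin{theorem}[Strip approximation]\label{T:strip}
Let $\mu$ be a spread-out probability measure on $G$, let $(B_+,\lambda_+)$ be a $\mu$-boundary, and let $(B_-,\lambda_-)$ be a $\check\mu$-boundary. Let $S(\gamma_-,\gamma_+)\subset G$ be a measurable $G$-equivariant family of sets, indexed by $B_-\times B_+$, such that $e\in S(\gamma_-,\gamma_+)$ with positive $\lambda_-\otimes\lambda_+$-probability. Suppose that for some gauge and almost every pair $(\gamma_-,\gamma_+)$,
$$\frac1n\log^+m\big(S(\gamma_-,\gamma_+)\cap\g_{|x_n|}\big)\to0$$
in probability. Then $(B_+,\lambda_+)$ is the Poisson boundary of $(G,\mu)$.
\end{theorem}

Here the gauge need not be sub-additive or temperate. A family of sets is called measurable if membership is a jointly measurable condition.

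\subsection{Applications}

A measure on the isometry group of a Gromov hyperbolic space $\mathbb X$ is \emph{non-elementary} if the closed subgroup generated by its support has unbounded orbits in $\mathbb X$ and no finite orbit in $\partial\mathbb X$.

\begin{theorem}\label{T:hyp}
Let $G$ be a closed group of isometries of a proper geodesic Gromov hyperbolic space $(\mathbb X,d)$ with base point $o$. Let $\mu$ be a non-elementary spread-out probability measure on $G$ with $\int\log^+d(o,go)\,d\mu(g)<\infty$. Then $\partial\mathbb X$ with the hitting measure is the Poisson boundary of $(G,\mu)$.
\end{theorem}

In \cite{FT} this is proved under a finite first moment and a growth condition. For word hyperbolic groups it is known when the entropy is finite, by \cite{Ka} with a logarithmic moment and by Chawla-Forghani-Frisch-Tiozzo \cite{CFFT} without. Theorem \ref{T:hyp} allows the entropy to be infinite, as \cite{FT19} does for free semigroups. Some hypothesis on $\mu$ is needed even for free groups, by Chawla-Frisch \cite{CF}.

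\subsection{Historical remarks}

The proof of \eqref{E:discrete} applies Kingman's theorem \cite{Ki} to the inequality $\mu^{*(n+k)}(xy)\geq\mu^{*n}(x)\mu^{*k}(y)$. Kaimanovich-Woess \cite{KW} carried it over to measures bi-invariant under a compact open subgroup, but the inequality fails for general densities. We recover it for the infimum of a density over the sets $KgK$. This gives processes which are subadditive ``in exponential mean'', and Lemma \ref{L:kingman} shows that such processes converge. A different relaxation of subadditivity is studied in \cite{De83}.

The comparison of densities by the Borel-Cantelli lemma comes from the theory of stationary processes, see Barron \cite{Ba} and Algoet-Cover \cite{AC}, and was brought to this problem in \cite{FT}. Our Lemma \ref{L:FT} is a weighted form of the key estimate of \cite{FT}. Proposition \ref{P:tail} adapts an entropy computation from \cite{KV}, and the passage from an entropy criterion to rays and strips is that of \cite{Ka}.

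Entropy at a given scale is a standard tool in fractal geometry; for Lie groups, see \cite{KK}. For the walk on the affine group which generates a Bernoulli convolution, Theorem \ref{T:unit} amounts to the exact dimensionality proved by Feng-Hu \cite{FH}.

\section{Furstenberg and two-sided entropies}

We denote by $U$ the shift on the space of increments, which preserves $\PP$ and is ergodic. The modular function is defined by $m(Eg)=\Delta(g)m(E)$, so that $m(Kg)=\Delta(g)$. We write $\log^-t:=\max\{0,-\log t\}$. The letter $C$ stands for constants, at least $1$, which may change from line to line. They depend only on $G$, $K$ and on data declared fixed, and never on time or on the measures $\sigma,\tau$ below.

We choose $\rho_n$ finite everywhere, and equal to zero on an $m$-null set carrying the singular part of $\mu^{*n}$. Then the restriction of $\mu^{*n}$ to $\{\rho_n>0\}$ is $\rho_nm$. The mass of the singular part is submultiplicative in $n$, so it decays exponentially if $\mu$ is spread-out. In that case, almost surely $\rho_n(x_n)>0$ for all large $n$.

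\begin{lemma}[cf.\ \cite{AC}]\label{L:BC}
If $F_n\geq0$ and $\sup_n\EE F_n<\infty$, then almost surely $F_n\leq n^2$ for all large $n$. In particular, if $\mu$ is spread-out and $p_n\geq0$ are Borel functions with $\int p_n\,dm\leq1$, then almost surely $p_n(x_n)\leq n^2\rho_n(x_n)$ for all large $n$.
\end{lemma}

\begin{proof}
Use Markov's inequality and Borel-Cantelli. For the second claim, note that the integral of $p_n(x_n)/\rho_n(x_n)$ over $\{\rho_n(x_n)>0\}$ is at most $1$.
\end{proof}

\subsection{Furstenberg entropy}

Let $\mu$ be spread-out and let $(B,\lambda)$ be a $\mu$-boundary, that is, an equivariant quotient $\pr:(\partial G,\nu)\to(B,\lambda)$. Thus $x_\infty^\lambda=\pr(x^\nu_\infty)$ and $x_\infty^\lambda\circ U=g_1^{-1}x_\infty^\lambda$. For $\mu^{*n}$-almost every $g$ one has $g\lambda\ll\lambda$. We fix a jointly measurable version of the derivative and set
$$R_n^\lambda:=\frac{dx_n\lambda}{d\lambda}(x_\infty^\lambda),\qquad h(\lambda):=\EE\log R_1^\lambda\in[0,+\infty].$$
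The number $h(\lambda)$ is the \emph{Furstenberg entropy}. We use the following standard facts (see \cite{De} and \cite{FT}, Section 2).

\begin{enumerate}
\item[(B1)] The law of $(g_1,\dots,g_n,x_\infty^\lambda)$ has density $\frac{d(g_1\cdots g_n)\lambda}{d\lambda}(\gamma)$ with respect to $\mu^{\otimes n}\otimes\lambda$. In particular, $\int\frac{dg\lambda}{d\lambda}(\gamma)\,d\mu^{*n}(g)=1$ for $\lambda$-almost every $\gamma$.
\item[(B2)] Almost surely $0<R_n^\lambda<\infty$, $\ R_{n+k}^\lambda=R_n^\lambda\cdot (R_k^\lambda\circ U^n)$, and $\frac1n\log R_n^\lambda\to h(\lambda)$.
\item[(B3)] (Derriennic) $h(\nu)$ equals the \emph{asymptotic entropy} $I(x_1,\TT)$, where $I$ denotes mutual information and $\TT$ is the tail $\sigma$-algebra of $(x_n)$.
\end{enumerate}

\subsection{Two-sided entropy}

For a probability measure $\sigma$ on $G$, put
$$f_\sigma(g):=\frac{\sigma(KgK)}{m(KgK)}.$$
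This Borel function is positive on the support of $\sigma$, and it is at most $1$ because $m(KgK)\geq m(gK)=1$. By definition, $\HH(\sigma)=-\int\log f_\sigma\,d\sigma$.

\begin{lemma}\label{L:cover}
Fix a compact symmetric set $L$. For all $g\in G$ and all finite measures $\sigma,\tau$ with $\tau(G)\leq1$:
\begin{enumerate}
\item $m(LgL)\leq C\,m(KgK)$;
\item each of $\displaystyle\int_{LgL}\frac{d\sigma(y)}{\sigma(KyK)}$, $\displaystyle\int_{gL}\frac{d\sigma(y)}{\sigma(yK)}$, $\displaystyle\int_{Lg}\frac{d\sigma(y)}{\sigma(Ky)}$ is at most $C$;
\item each of $\displaystyle\int\frac{\tau(LyL)}{\sigma(KyK)}\,d\sigma(y)$, $\displaystyle\int\frac{\tau(yL)}{\sigma(yK)}\,d\sigma(y)$, $\displaystyle\int\frac{\tau(Ly)}{\sigma(Ky)}\,d\sigma(y)$ is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be a compact symmetric neighbourhood of $e$ with $V^2\subset K$, and cover $L$ by $Va_1,\dots,Va_N$. Then $L$ is also covered by the sets $a_i^{-1}V$. Hence $LgL\subset\bigcup_{i,j}a_i^{-1}KgKa_j$, which gives (1).

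The set $LgL$ is also covered by the $N^2$ sets $Va_iga_j^{-1}V$. If $y$ belongs to one of them, then that set is contained in $KyK$. So each contributes at most $1$ to the first integral in (2). The one-sided cases are identical. Finally, (3) follows from (2) by Fubini's theorem, since $z\in LyL$ if and only if $y\in LzL$, and likewise on one side.
\end{proof}

Parts (1) and (3) show that the finiteness of $\HH(\mu)$ and of $\DD(\mu)$ is independent of $K$.

\begin{remark}
If $K$ generates $G$ and $\mu$ has finite first moment for the word length $|\cdot|$, then $\HH(\mu)$ and $\DD(\mu)$ are finite. Indeed, $|\log\Delta(g)|\leq C|g|$, and $\tau:=c_1e^{-c_2|\cdot|}m$ is a probability measure for suitable $c_1,c_2>0$. Part (3) gives $\int e^{-c_2|g|}f_\mu(g)^{-1}d\mu(g)<\infty$, whence $\HH(\mu)<\infty$.
\end{remark}

The next lemma compares $f_\sigma$ with an arbitrary measure smoothed on both sides.

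\begin{lemma}\label{L:smooth}
Fix a compact symmetric set $L$. If $\sigma$ is a probability measure and $\tau(G)\leq1$, then
$$\int_G\frac1{f_\sigma(g)}\int_L\tau(wgL)\,dm(w)\,d\sigma(g)\leq C.$$
\end{lemma}

\begin{proof}
Given $g$, consider the symmetric set $E:=L^2\cap gL^2g^{-1}$. If $z=agb$ with $a,b\in K$, then every $w\in aE$ satisfies $w\in KL^2$ and $w^{-1}z\in gL^2K$. Therefore
$$m(E)\,m(KgK)\leq\iint1_{KL^2}(w)\,1_{gL^2K}(w^{-1}z)\,dm(w)\,dm(z)=m(KL^2)\,m(L^2K).$$
Now let $E_z:=\{w\in L: z\in wgL\}$, which is empty unless $z\in LgL$. If $w_0,w\in E_z$, then $w_0^{-1}w=(w_0^{-1}z)(w^{-1}z)^{-1}\in E$, so $m(E_z)\leq m(E)$. Hence
$$\int_L\tau(wgL)\,dm(w)=\int m(E_z)\,d\tau(z)\leq C\,\frac{\tau(LgL)}{m(KgK)},$$
and we conclude by Lemma \ref{L:cover}(3).
\end{proof}

\subsection{Test densities}

A \emph{test density} is an upper semicontinuous function $p:G\to[0,1]$ with $\int p\,dm\leq1$. By Fatou's lemma, the convolution $p*p'(z)=\int p(w)p'(w^{-1}z)\,dm(w)$ of two test densities is again one. The \emph{lower envelope} of $p$ is
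$$\env p(g):=\inf_{z\in KgK}p(z).$$
It is also a test density, because $\{\env p<t\}=K\{p<t\}K$ is open. Lower envelopes have the supermultiplicativity which densities lack.

\begin{lemma}\label{L:env}
Let $p,p'$ be test densities and let $\sigma$ be a probability measure.
\begin{enumerate}
\item We have $\env{p*p'}\geq\env p*\env{p'}$, and $\env{p*p'}(gg')\geq\env p(g)\,\env{p'}(g')$ for all $g,g'\in G$.
\item If finite measures $\eta,\eta'$ satisfy $\eta(zK)\leq\env p(z)$ and $\eta'(zK)\leq\env{p'}(z)$ for all $z$, then $\eta*\eta'(zK)\leq\env{p*p'}(z)$ for all $z$.
\item $\int(\env p/f_\sigma)\,d\sigma\leq C$.
\item There is a test density $q_\sigma$ such that $f_\sigma(g)\leq C\,\env{q_\sigma}(z)$ whenever $z\in KgK$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a,b\in K$, left invariance of $m$ gives
\begin{equation}\label{E:ab}
p*p'(azb)=\int p(aw)\,p'(w^{-1}zb)\,dm(w).
\end{equation}
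The first inequality in (1) follows at once. For the second, take $z=gg'$ and restrict the integral to $w\in gK$, where $aw\in KgK$ and $w^{-1}zb\in Kg'K$.

For (2), note that if $w\in xK$ then $w^{-1}zb\in Kx^{-1}zK$, so $\eta'(x^{-1}zK)\leq p'(w^{-1}zb)$. Averaging over $w\in xK$ and integrating in $x$,
$$\eta*\eta'(zK)\leq\int\!\!\int_{xK}p'(w^{-1}zb)\,dm(w)\,d\eta(x)=\int\eta(wK)\,p'(w^{-1}zb)\,dm(w).$$
As $\eta(wK)\leq p(aw)$, this is at most \eqref{E:ab}.

For (3), we have $\env p(g)\,m(KgK)\leq\tau(KgK)$ with $\tau=pm$, so Lemma \ref{L:cover}(3) applies.

For (4), define
$$q_\sigma(u):=\int\frac{1_{K^3yK^3}(u)}{m(K^3yK^3)}\,d\sigma(y).$$
It is at most $1$, has integral $1$, and is upper semicontinuous by Fatou's lemma. Let $u\in K^2gK^2$. For $y\in KgK$ we have $u\in K^3yK^3$ and $m(K^3yK^3)\leq m(K^4gK^4)\leq C\,m(KgK)$. Thus $q_\sigma(u)\geq f_\sigma(g)/C$. It remains to observe that $KzK\subset K^2gK^2$.
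\end{proof}

\section{The Shannon theorem at unit scale}\label{S:unit}

In this section $\mu$ is any probability measure with $\HH(\mu)<\infty$. We write $f_n:=f_{\mu^{*n}}$ and $q_n:=q_{\mu^{*n}}$, and consider
$$X_n:=-\log f_n(x_n)\geq0,\qquad Y_n:=-\log\mu^{*n}(x_nK)\geq0,\qquad Z_n:=X_n-Y_n.$$
We do not treat $Y_n$ directly. Instead we show that both $X_n$ and $Z_n$ are subadditive in the following weak sense.

\subsection{Subadditivity in exponential mean}

A \emph{subdivision} of $n$ is a sequence of integers $0=n_0<n_1<\dots<n_k=n$. Its lengths are $l_i:=n_i-n_{i-1}$.

\begin{lemma}\label{L:kingman}
Let $(W_n)$ be real random variables with $\EE W_1^+<\infty$ and $\sup_n\EE e^{-W_n}<\infty$. Suppose that there is $C_0\geq1$ such that for every $n$ and every subdivision of $n$,
\begin{equation}\label{E:submean}
\EE\exp\frac12\Big(W_n-\sum_{i=1}^kW_{l_i}\circ U^{n_{i-1}}\Big)\leq C_0^k.
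\end{equation}
Then each $W_n$ is integrable, and $W_n/n$ converges almost surely and in $L^1$ to a constant in $[0,\infty)$.
\end{lemma}

\begin{proof}
The negative parts $W_n^-$ are bounded in $L^1$, and \eqref{E:submean} with all $l_i=1$ shows that $W_n^+$ is integrable. Let $c(l):=2\log(2C_0l^2)$ and define
$$W_n^*:=\min\ \sum_{i=1}^k\big(W_{l_i}\circ U^{n_{i-1}}+c(l_i)\big),$$
the minimum being over all subdivisions of $n$. Then $W_n^*$ is integrable, and concatenating subdivisions gives $W^*_{n+n'}\leq W_n^*+W^*_{n'}\circ U^n$.

The trivial subdivision gives $W_n^*\leq W_n+c(n)$. In the other direction, bounding a maximum by a sum,
$$\EE e^{(W_n-W_n^*)/2}\leq\sum_{k\geq1}\ \sum_{l_1,\dots,l_k\geq1}C_0^k\prod_{i=1}^k\frac1{2C_0l_i^2}=\sum_{k\geq1}\Big(\frac{\pi^2}{12}\Big)^k<5.$$
Using Lemma \ref{L:BC}, we get $(W_n-W_n^*)/n\to0$ almost surely and in $L^1$. Also, $\EE W_n^*$ is bounded below. Kingman's subadditive ergodic theorem \cite{Ki} now shows that $W_n^*/n$ converges almost surely and in $L^1$ to a nonnegative constant.
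\end{proof}

\begin{proposition}\label{P:XZ}
The sequences $(X_n)$ and $(Z_n)$ satisfy the hypotheses of Lemma \ref{L:kingman}.
\end{proposition}

\begin{proof}
We have $Z_1\leq X_1$, $\EE X_1=\HH(\mu)<\infty$ and $X_n\geq0$. Given a subdivision of $n$, the variables $y_i:=x_{n_{i-1}}^{-1}x_{n_i}$ are independent, with laws $\mu^{*l_i}$ and product $x_n$. Let $Q:=q_{l_1}*\dots*q_{l_k}$. By Lemma \ref{L:env}(3),
\begin{equation}\label{E:Q}
\EE\,\frac{\env Q(x_n)}{f_n(x_n)}\leq C.
\end{equation}
By Lemma \ref{L:env}(1) and (4), $\prod_if_{l_i}(y_i)\leq C^k\env Q(x_n)$. Hence $\EE\exp(X_n-\sum_iX_{l_i}\circ U^{n_{i-1}})\leq C^{k+1}$, which implies \eqref{E:submean} for $(X_n)$.

To treat $(Z_n)$, define measures $\eta_l$ by
$$d\eta_l(y):=\frac{f_l(y)}{\mu^{*l}(yK)}\,d\mu^{*l}(y).$$
By Lemma \ref{L:env}(4) and Lemma \ref{L:cover}(2), for all $z$
$$\eta_l(zK)\leq C\,\env{q_l}(z)\int_{zK}\frac{d\mu^{*l}(y)}{\mu^{*l}(yK)}\leq C\,\env{q_l}(z).$$
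Integrating over $z$ gives $\EE e^{-Z_l}=\eta_l(G)=\int\eta_l(zK)\,dm(z)\leq C$.

The measure $\eta:=\eta_{l_1}*\dots*\eta_{l_k}$ is equivalent to $\mu^{*n}$, and $\eta(zK)\leq C^k\env Q(z)$ by Lemma \ref{L:env}(2). Write
$$\exp\Big(Z_n-\sum_iZ_{l_i}\circ U^{n_{i-1}}\Big)=\left[\frac{\mu^{*n}(x_nK)}{\eta(x_nK)}\prod_i\frac{f_{l_i}(y_i)}{\mu^{*l_i}(y_iK)}\right]\cdot\left[\frac{\eta(x_nK)}{f_n(x_n)}\right].$$
The first bracket has expectation $\int\frac{\mu^{*n}(zK)}{\eta(zK)}\,d\eta(z)$, which is at most $C$ by Lemma \ref{L:cover}(3). The second has expectation at most $C^{k+1}$ by \eqref{E:Q}. The Cauchy-Schwarz inequality gives \eqref{E:submean} for $(Z_n)$.
\end{proof}

Since $Y_n=X_n-Z_n$, we obtain constants $0\leq h_G(\mu)\leq\bar h<\infty$ such that
\begin{equation}\label{E:limits}
\frac{X_n}n\to\bar h,\qquad\frac{Y_n}n\to h_G(\mu)\qquad\text{almost surely and in }L^1.
\end{equation}
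If $K'$ is another compact symmetric neighbourhood of $e$, then $\mu^{*n}(x_nK')/\mu^{*n}(x_nK)$ and its inverse have bounded expectation by Lemma \ref{L:cover}(3). So $h_G(\mu)$ does not depend on $K$, by Lemma \ref{L:BC}. This proves the first part of Theorem \ref{T:unit}.

\subsection{Comparison with the asymptotic entropy}

\begin{proposition}\label{P:tail}
We have $h_G(\mu)\leq I(x_1,\TT)$.
\end{proposition}

\begin{proof}
Let $V$ be an open symmetric neighbourhood of $e$ with $V^4\subset K$, and take a maximal family of disjoint translates $a_iV$. It is countable, and the sets $a_iV^2$ cover $G$. So there is a Borel partition of $G$ whose $i$-th cell lies between $a_iV$ and $a_iV^2$. Let $P_j$ be the cell containing $x_j$. Then $P_j\subset x_jK$ and $m(P_j)\geq m(V)$. By Gibbs' inequality and Lemma \ref{L:env}(4), its Shannon entropy satisfies
\begin{equation}\label{E:cell}
\EE Y_j\leq H(P_j)\leq-\EE\log\int_{P_j}q_j\,dm\leq\EE X_j+C<\infty.
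\end{equation}

For $n>j$, let $Q:=q_j*q_{n-j}$. For a cell $P$ and a point $z$ with $\env Q(z)>0$, put
$$\kappa(P,z):=\frac1{\env Q(z)}\int_P\env{q_j}(w)\,\env{q_{n-j}}(w^{-1}z)\,dm(w).$$
By Lemma \ref{L:env}(1), $\sum_P\kappa(P,z)\leq1$, and $\env Q(x_n)>0$ almost surely. If $w\in P_j$, then $w\in x_jK$ and $w^{-1}x_n\in Kx_j^{-1}x_n$. So Lemma \ref{L:env}(4) gives
$$\kappa(P_j,x_n)\geq\frac{f_j(x_j)\,f_{n-j}(x_j^{-1}x_n)}{C\,\env Q(x_n)}.$$
By Gibbs' inequality and \eqref{E:Q},
$$H(P_j\mid x_n)\leq-\EE\log\kappa(P_j,x_n)\leq\EE X_j+\EE X_{n-j}-\EE X_n+C.$$
By the Markov property the left side equals $H(P_j\mid x_n,x_{n+1},\dots)$, which increases to $H(P_j\mid\TT)$ as $n\to\infty$. Average over $n=2j,3j,\dots,Nj$ and let $N\to\infty$. The sum telescopes, and \eqref{E:limits} yields
\begin{equation}\label{E:condtail}
H(P_j\mid\TT)\leq\EE X_j-j\bar h+C=o(j).
\end{equation}

Finally, let $\mathcal Q$ be a finite partition into tail events. Once $g_1,\dots,g_{i-1}$ are fixed, $\mathcal Q$ becomes a partition into tail events of the walk with increments $g_i,g_{i+1},\dots$. Thus $I(g_i,\mathcal Q\mid g_1,\dots,g_{i-1})\leq I(x_1,\TT)$. Summing over $i\leq j$ and taking the supremum over $\mathcal Q$, we get $I(P_j,\TT)\leq jI(x_1,\TT)$. Together with \eqref{E:cell} and \eqref{E:condtail},
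$$\EE Y_j\leq I(P_j,\TT)+H(P_j\mid\TT)\leq jI(x_1,\TT)+o(j).\qedhere$$
\end{proof}

\section{The Shannon-McMillan-Breiman theorem}\label{S:SMB}

From now on $\mu$ is spread-out. Fix any $\ell$ such that $\mu^{*\ell}$ is not singular. Fix also a compact symmetric set $L\supset K$ and a number $M$ such that $\Lambda:=L\cap\{0<\rho_\ell\leq M\}$ has positive $\mu^{*\ell}$-measure. The restriction $\alpha$ of $\mu^{*\ell}$ to $\Lambda$ satisfies
\begin{equation}\label{E:alpha}
0\neq\alpha\leq M\,1_L\,m.
\end{equation}

\subsection{Identification of the limit}

The following estimate extends (\cite{FT}, Lemma 3.3) and is proved in the same way. Neither it nor the next lemma assumes finite entropy.

\begin{lemma}\label{L:FT}
Let $0\leq s<n$ and let $\phi\geq0$ be a Borel function on $G^{n-s}$. Suppose that the image $\theta$ of $\phi\,\mu^{\otimes(n-s)}$ under the product map satisfies $\theta\leq Nm$ for some number $N$. Then
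$$\EE\big[\rho_n(x_n)\,R_s^\nu\,\phi(g_{s+1},\dots,g_n)\big]\leq N.$$
\end{lemma}

\begin{proof}
By (B1), the expectation equals
$$\int_{\partial G}\int_G\frac{dx\nu}{d\nu}(\xi)\left[\int_G\rho_n(xy)\,\frac{dxy\nu}{d\nu}(\xi)\,d\theta(y)\right]d\mu^{*s}(x)\,d\nu(\xi).$$
Since $\theta\leq Nm$ and $m$ is left invariant, the bracket is at most $N\int\frac{dz\nu}{d\nu}(\xi)\,d\mu^{*n}(z)=N$. The remaining integral equals $1$.
\end{proof}

\begin{lemma}\label{L:tight}
For every $\epsilon>0$, we have $\PP\big(\rho_n(x_n)R_n^\nu>e^{\epsilon n}\big)\to0$.
\end{lemma}

\begin{proof}
Given $\delta>0$, choose $r$ and then $N$ so that the event $E:=\{0<\rho_r(x_r)\leq N,\ R_r^\nu\leq N\}$ has probability at least $1-\delta$. Let $n\geq r$ and $s=n-r$. On $U^{-s}E$ we have $R_n^\nu\leq NR_s^\nu$, by (B2). Apply Lemma \ref{L:FT} to the indicator function of $\{0<\rho_r(g_{s+1}\cdots g_n)\leq N\}$. It gives $\EE[\rho_n(x_n)R_n^\nu\,1_{U^{-s}E}]\leq N^2$, so the probability in question is at most $\delta+N^2e^{-\epsilon n}$.
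\end{proof}

\begin{proposition}\label{P:upper}
If $\HH(\mu)<\infty$, then $h_G(\mu)=\bar h=h(\nu)$. Moreover, $-\frac1n\log\rho_n(x_n)$ converges to $h(\nu)$ in probability, and its upper limit is almost surely at most $h(\nu)$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:env}(4) and Lemma \ref{L:BC}, almost surely $f_n(x_n)\leq Cq_n(x_n)\leq Cn^2\rho_n(x_n)$ for large $n$. Therefore
\begin{equation}\label{E:upper}
\limsup_n\left(-\frac1n\log\rho_n(x_n)\right)\leq\bar h\qquad\text{almost surely.}
\end{equation}
Comparing with Lemma \ref{L:tight} and (B2), we find $h(\nu)\leq\bar h$.

Next, $y:=x_\ell^{-1}x_{\ell+n}$ has law $\mu^{*n}$ and is independent of $x_\ell$. By \eqref{E:alpha} and Lemma \ref{L:smooth},
$$\EE\left[1_\Lambda(x_\ell)\,\frac{\mu^{*(\ell+n)}(x_\ell yK)}{f_n(y)}\right]\leq C.$$
By Lemma \ref{L:BC}, almost surely on the event $\{x_\ell\in\Lambda\}$ we have $X_n\circ U^\ell-Y_{\ell+n}\leq2\log n$ for large $n$. This event has positive probability, so $\bar h\leq h_G(\mu)$.

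Finally, $h_G(\mu)\leq h(\nu)$ by Proposition \ref{P:tail} and (B3). Hence the three numbers coincide. Convergence in probability follows from \eqref{E:upper}, Lemma \ref{L:tight} and (B2).
\end{proof}

This completes the proof of Theorem \ref{T:unit}.

\subsection{The almost sure lower bound}

We will apply Lemma \ref{L:FT} from the last time before $n$ at which a block of $\ell$ increments has product in $\Lambda$. The increments after this block are weighted by
$$\psi(g):=f_1(g)\,\frac{m(Kg)}{\mu(Kg)}.$$
Note that $\int\log^-\psi\,d\mu\leq\HH(\mu)+\DD(\mu)$.

\begin{lemma}\label{L:weight}
Let $\zeta:=\psi\mu$. There is $C_1\geq1$ such that $\alpha*\zeta^{*r}\leq C_1^{r+1}m$ for all $r\geq0$.
\end{lemma}

\begin{proof}
Let $p$ be a test density. Since $m(Ky)=\Delta(y)$, the measure $(\env p\,m)*\zeta$ has density
$$F(z)=\int\env p(zy^{-1})\,\Delta(y)^{-1}\,d\zeta(y)=\int\env p(zy^{-1})\,\frac{f_1(y)}{\mu(Ky)}\,d\mu(y).$$
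Let $a,b\in K$. We have $\env p(zy^{-1})\leq\int_{zy^{-1}K}p(aw)\,dm(w)$, and $w\in zy^{-1}K$ if and only if $y\in Kw^{-1}z$. By Lemma \ref{L:env}(4), Lemma \ref{L:cover}(2) and \eqref{E:ab},
$$F(z)\leq\int p(aw)\int_{Kw^{-1}z}\frac{f_1(y)}{\mu(Ky)}\,d\mu(y)\,dm(w)\leq C\int p(aw)\,\env{q_1}(w^{-1}z)\,dm(w)\leq C\,p*q_1(azb).$$
Thus $(\env p\,m)*\zeta\leq C\,\env{p*q_1}\,m$. Now \eqref{E:alpha} gives $\alpha\leq C\,\env{p_0}\,m$ for the test density $p_0:=1_{KLK}/m(KLK)$. By induction, $\alpha*\zeta^{*r}\leq C^{r+1}\,\env{p_0*q_1^{*r}}\,m$, and test densities are at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
By Lemmas \ref{L:FT} and \ref{L:weight}, the random variable
$$F_n:=\frac1n\sum_{s=0}^{n-\ell}C_1^{-(n-s)}\,\rho_n(x_n)\,R_s^\nu\,1_\Lambda(g_{s+1}\cdots g_{s+\ell})\prod_{i=s+\ell+1}^n\psi(g_i)$$
has expectation at most $1$. So almost surely $F_n\leq n^2$ for large $n$.

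Let $s(n)$ be the largest $s\leq n-\ell$ with $g_{s+1}\cdots g_{s+\ell}\in\Lambda$. By the ergodic theorem the integers $s$ with this property have a positive asymptotic density, so $s(n)/n\to1$. Keeping only the term $s=s(n)$, we get for large $n$
$$\log\rho_n(x_n)\leq-\log R^\nu_{s(n)}+3\log n+(n-s(n))\log C_1+\sum_{i=s(n)+1}^n\log^-\psi(g_i).$$
As $\log^-\psi$ is integrable, the last sum is $o(n)$ by the strong law of large numbers. By (B2), almost surely $\liminf_n(-\frac1n\log\rho_n(x_n))\geq h(\nu)$. Proposition \ref{P:upper} gives the matching upper bound.
\end{proof}

\section{Necessity of the entropy conditions}

\subsection{Infinite two-sided entropy}

\begin{lemma}\label{L:finite}
Suppose that there is a Borel function $p:G\to[0,\infty)$ with $\int p\,dm\leq1$ and $\int\log^-p\,d\mu^{*(2\ell+1)}<\infty$. Then $\HH(\mu)<\infty$.
\end{lemma}

\begin{proof}
Let $w,g,w'$ be independent, with $g$ of law $\mu$ and $w,w'$ of law $\alpha/\alpha(G)$. The law of $wgw'$ is at most $\alpha(G)^{-2}\mu^{*(2\ell+1)}$, so $\log^-p(wgw')$ is integrable. With $\tau:=pm$ we have $\int_Lp(wgw')\,dm(w')=\tau(wgL)$. Hence $p(wgw')/f_1(g)$ is integrable, by \eqref{E:alpha} and Lemma \ref{L:smooth}. Now use
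$$-\log f_1(g)\leq\log^-p(wgw')+\frac{p(wgw')}{f_1(g)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(3)]
Suppose that with positive probability the upper limit is less than $+\infty$. Then for some $c>0$, with positive probability $x_n$ lies in $E_n:=\{\rho_n\geq e^{-cn}\}$ for all large $n$. Note that $m(E_n)\leq e^{cn}$.

Let $r:=2\ell+1$. By L\'evy's conditional Borel-Cantelli lemma, almost surely on this event
$$\sum_{j\geq1}\PP\big(x_{rj}\notin E_{rj}\mid g_1,\dots,g_{r(j-1)}\big)=\sum_{j\geq1}\mu^{*r}\big(G\setminus x_{r(j-1)}^{-1}E_{rj}\big)<\infty.$$
Choose one sample path for which the sum converges, and use it to define the sets $E'_j:=x_{r(j-1)}^{-1}E_{rj}$. By left invariance $m(E_j')\leq e^{crj}$, so $p:=\sum_j2^{-j}e^{-crj}1_{E'_j}$ has integral at most $1$. Moreover,
$$\log^-p(z)\leq(cr+\log2)\min\{j:z\in E_j'\}\leq(cr+\log2)\Big(1+\sum_j1_{G\setminus E'_j}(z)\Big),$$
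which is $\mu^{*r}$-integrable. By Lemma \ref{L:finite}, $\HH(\mu)<\infty$.
\end{proof}

The same proof applies to $E_n=\{z:\mu^{*n}(zK)\geq e^{-cn}\}$. So for spread-out measures the hypothesis of Theorem \ref{T:unit} is also necessary.

\subsection{Infinite concentration}

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Convergence in probability is part of Proposition \ref{P:upper}. For $n\geq2$, consider
$$p_n(z):=\int q_1^{*(n-1)}(zy^{-1})\,\Delta(y)^{-1}\,d\mu(y),$$
which has integral at most $1$. If $y\in Kg_n$, then $x_ny^{-1}\in x_{n-1}K$ and $\Delta(y)\leq C\,m(Kg_n)$. Restricting the integral to such $y$ and using Lemma \ref{L:env}(1) and (4), we obtain
\begin{equation}\label{E:conc}
\log\frac{\mu(Kg_n)}{m(Kg_n)}\leq\log p_n(x_n)+Cn-\sum_{i=1}^{n-1}\log f_1(g_i).
\end{equation}
Since $\HH(\mu)<\infty$, the sum is almost surely $O(n)$. The left sides are i.i.d.\ and their positive parts have mean $\DD(\mu)=\infty$. By the second Borel-Cantelli lemma, $\limsup_n\frac1n\log p_n(x_n)=+\infty$ almost surely. By Lemma \ref{L:BC}, the same holds with $\rho_n$ in place of $p_n$.
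\end{proof}

\subsection{Differential entropy}

\begin{proof}[Proof of Corollary \ref{C:main}]
We first recall from \cite{De} why $H_n$ is finite for all $n\geq k$. For $n>k$, the mutual information $I(x_1,x_n)$ is the expectation of $\log(\rho_{n-1}(x_1^{-1}x_n)/\rho_n(x_n))$, a variable with integrable negative part. By the Markov property, $I(x_1,x_n)\leq I(x_1,x_{k+1})=H_{k+1}-H_k<\infty$. So this variable is integrable, and the claim follows by induction.

We may take $\ell=k$, and Lemma \ref{L:finite} with $p=\rho_{2k+1}$ gives $\HH(\mu)<\infty$. Next, take $n=k+1$ in \eqref{E:conc}. Since $\log p_n(x_n)\leq\log\rho_n(x_n)+p_n(x_n)/\rho_n(x_n)$, the right side of \eqref{E:conc} has integrable positive part. Hence $\DD(\mu)<\infty$, and Theorem \ref{T:main}(1) gives almost sure convergence.

For $n\geq k$, put $y:=x_{n-k}^{-1}x_n$. Using $f_n\leq Cq_n$ and $\log t\leq t$, we have
$$-\log\rho_n(x_n)\leq X_n+C+\frac{q_n(x_n)}{\rho_n(x_n)},\qquad\log\rho_n(x_n)\leq\log^+\rho_k(y)+\frac{\rho_n(x_{n-k}y)}{\rho_k(y)}.$$
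Both ratios have expectation at most $1$; for the second, condition on $x_{n-k}$. Thus $|\log\rho_n(x_n)|$ is at most $X_n$ plus a sequence bounded in $L^1$. By \eqref{E:limits}, the sequence $\frac1n\log\rho_n(x_n)$ is uniformly integrable, so it converges in $L^1$.
\end{proof}

\section{Relative entropy and the Poisson boundary}

We now prove the entropy criterion of (\cite{FT}, Theorem 4.3) for every spread-out measure. The numbers $h(\nu)$ and $h(\lambda)$ may both be infinite, so we do not compare them. We apply the ergodic theorem to the ratio of the two Radon-Nikodym cocycles instead.

\begin{theorem}[Entropy criterion]\label{T:criterion}
Let $\mu$ be spread-out and let $(B,\lambda)$ be a $\mu$-boundary. Suppose that for each $\epsilon>0$ there are measurable families of sets $A_n(\gamma)\subset G$, $\gamma\in B$, such that
\begin{enumerate}
\item $m(A_n(\gamma))\leq e^{\epsilon n}$ for all large $n$ and almost all $\gamma$;
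\item $\limsup_n\PP\big(x_n\in A_n(x_\infty^\lambda)\big)>0$.
\end{enumerate}
Then $(B,\lambda)$ is the Poisson boundary. If $\HH(\mu)<\infty$, the converse also holds.
\end{theorem}

\begin{proof}
Let $T_n:=R_n^\nu/R_n^\lambda$. By (B2), $\log T_n=\sum_{i<n}\log T_1\circ U^i$. By (B1),
$$\EE\,\frac1{T_1}\leq\iint\frac{dg\lambda}{d\lambda}(\pr\xi)\,d\nu(\xi)\,d\mu(g)=1.$$
Recall that $\log t\geq1-1/t$, with equality only at $t=1$. Hence $\delta:=\EE\log T_1$ is well defined in $[0,+\infty]$, and it vanishes only if $T_1=1$ almost surely. By the ergodic theorem, $\frac1n\log T_n\to\delta$ almost surely.

Suppose that $\delta>0$, and pick $\epsilon$ with $0<3\epsilon<\delta$. Since $\rho_n(x_n)R_n^\lambda=\rho_n(x_n)R_n^\nu/T_n$, Lemma \ref{L:tight} shows that the event
$$E_n:=\{0<\rho_n(x_n)R_n^\lambda\leq e^{-2\epsilon n}\}$$
has probability tending to $1$. On $\{\rho_n>0\}\times B$, the law of $(x_n,x_\infty^\lambda)$ has density $\rho_n(g)\frac{dg\lambda}{d\lambda}(\gamma)$ with respect to $m\otimes\lambda$. So for large $n$
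$$\PP\big(E_n\cap\{x_n\in A_n(x_\infty^\lambda)\}\big)\leq e^{-2\epsilon n}\int m(A_n(\gamma))\,d\lambda(\gamma)\leq e^{-\epsilon n}.$$
This contradicts (2).

Therefore $T_n=1$ almost surely for all $n$. The probability densities $\frac{dg\nu}{d\nu}(\xi)$ and $\frac{dg\lambda}{d\lambda}(\pr\xi)$ with respect to $\mu^{*n}\otimes\nu$ then agree where the first is positive, hence almost everywhere. By (B1), $\EE[F\mid x_\infty^\nu]=\EE[F\mid x_\infty^\lambda]$ for every bounded function $F$ of finitely many increments. By density the same holds for all $F\in L^1(\PP)$. Taking for $F$ the bounded functions of $x_\infty^\nu$, we see that $\pr$ is an isomorphism.

For the converse, take $A_n(\xi):=\{g:\rho_n(g)\frac{dg\nu}{d\nu}(\xi)\geq e^{-\epsilon n}\}$. Then (1) follows from (B1), and (2) follows from Proposition \ref{P:upper} and (B2).
\end{proof}

\section{Approximation criteria}

Both criteria now follow by Kaimanovich's arguments (\cite{Ka}, Sections 5 and 6).

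\subsection{Ray approximation}

\begin{proof}[Proof of Theorem \ref{T:ray}]
Let $c$ be the constant of the temperate metric, and let $A_n(\gamma)$ be the ball of radius $\epsilon n/(2c)$ around $\pi_n(\gamma)$. Its measure is at most $ce^{\epsilon n/2}$, and $\PP(x_n\in A_n(x_\infty^\lambda))\to1$. Apply Theorem \ref{T:criterion}.
\end{proof}

\subsection{Strip approximation}

\begin{proof}[Proof of Theorem \ref{T:strip}]
Extend the increments to an i.i.d.\ sequence $(g_i)_{i\in\mathbb Z}$. Let $b_+\in B_+$ and $b_-\in B_-$ be the boundary points of the walks with increments $g_1,g_2,\dots$ and $g_0^{-1},g_{-1}^{-1},\dots$, respectively. Then $b_-$ is independent of the forward walk, and $b_\pm\circ U^n=x_n^{-1}b_\pm$. By equivariance, for all $n$
$$\PP\big(x_n\in S(b_-,b_+)\big)=\PP\big(e\in S(b_-,b_+)\big)=:\beta>0.$$

Let $t_n$ be the least integer $t\geq1$ with $\PP(|x_n|\leq t)\geq1-\beta/2$. By minimality, $\PP(|x_n|\geq t_n)\geq\beta/2$. So the hypothesis implies that $\frac1n\log^+m(S(\gamma_-,\gamma_+)\cap\g_{t_n})\to0$ for almost every pair $(\gamma_-,\gamma_+)$.

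Given $\epsilon>0$, let $A_n(\gamma_-,\gamma_+)$ be the set $S(\gamma_-,\gamma_+)\cap\g_{t_n}$ if its measure is at most $e^{\epsilon n}$, and the empty set otherwise. Then
$$\liminf_n\PP\big(x_n\in A_n(b_-,b_+)\big)\geq\beta/2.$$
By independence and Fubini's theorem, for each large $n$ there is a point $\gamma_n\in B_-$ such that $\PP(x_n\in A_n(\gamma_n,b_+))\geq\beta/3$. Theorem \ref{T:criterion} applies to the families $A_n(\gamma_n,\cdot)$.
\end{proof}

\section{Applications and examples}

\subsection{Groups of isometries of Gromov hyperbolic spaces}

We use the following result of Benoist-Quint (\cite{BQ}, Proposition 3.2; see also \cite{FT}, Section 8.2). For any non-elementary probability measure on the isometry group of a proper geodesic hyperbolic space $\mathbb X$, the sequence $x_no$ converges almost surely to a point of $\partial\mathbb X$, and $\partial\mathbb X$ with the hitting measure is a $\mu$-boundary.

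\begin{proof}[Proof of Theorem \ref{T:hyp}]
Let $\lambda_+$ and $\lambda_-$ be the hitting measures of $\mu$ and $\check\mu$. Since $\mu$ is non-elementary, the stationary measure $\lambda_+$ is not a point mass. So $\lambda_-\otimes\lambda_+$ is not concentrated on the diagonal.

For $\gamma_-\neq\gamma_+$, let $S(\gamma_-,\gamma_+)$ be the set of $g\in G$ such that $go$ lies within distance $r$ of some geodesic line joining $\gamma_-$ to $\gamma_+$. On the diagonal, let $S$ be empty. This family is equivariant. It is measurable because, by the Arzel\`a-Ascoli theorem, membership is a closed condition off the diagonal. For $r$ large, $e\in S(\gamma_-,\gamma_+)$ with positive probability.

The sets $\g_t:=\{g:d(o,go)\leq t\}$ are compact. Geodesic lines with the same endpoints are at uniformly bounded Hausdorff distance. Hence the points $go$ with $g\in S(\gamma_-,\gamma_+)\cap\g_t$ are covered by $O(t)$ balls of some fixed radius $r'$. The elements sending $o$ into one such ball lie in a left translate of $\g_{2r'}$. Therefore $m(S(\gamma_-,\gamma_+)\cap\g_t)=O(t)$.

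Finally, the logarithmic moment and Borel-Cantelli give, almost surely,
$$\log\big(1+d(o,x_no)\big)\leq\log n+\max_{i\leq n}\log\big(1+d(o,g_io)\big)=o(n).$$
We conclude by Theorem \ref{T:strip}.
\end{proof}

\subsection{Motions of the plane and the affine group}

We close by showing that cases (2) and (3) of Theorem \ref{T:main} occur in connected Lie groups. Let $w_j:=c/(j^2\log j)$ for $j\geq2$, with $c$ chosen so that $\sum w_j=1$. Then
$$-\sum_jw_j\log w_j<\infty,\qquad\sum_jjw_j=\infty,\qquad n\sum_{j>\epsilon n}w_j\to0\quad\text{for all }\epsilon>0.$$

\begin{example}\label{X:plane}
Let $G$ be the group of orientation-preserving isometries of $\mathbb R^2$, and let $K:=\{g:\|g(0)\|\leq1\}$. Let $u_j$ be the translation by $(3^j,0)$, and let $\mu$ have density $\sum_jw_j1_{u_jK}$. The sets $u_jK$ are disjoint, so the density is bounded and $H_1=-\sum w_j\log w_j$ is finite.

For each $\epsilon>0$, with probability tending to $1$ we have $\|x_n(0)\|\leq n(3^{\epsilon n}+1)$. Since $m\{g:\|g(0)\|\leq R\}=R^2$, Theorem \ref{T:criterion} shows that the Poisson boundary is trivial, so $h(\nu)=0$.

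On the other hand, for $g\in u_jK$ the set $KgK$ contains all motions which send $0$ to within distance $1$ of the circle of radius $\|g(0)\|$ about $0$. Thus $m(KgK)\geq3^j$, and $\HH(\mu)=\infty$. Hence $\limsup_n(-\frac1n\log\rho_n(x_n))=+\infty$ almost surely.
\end{example}

\begin{example}
Let $G$ be the group of maps $(a,b):t\mapsto at+b$ with $a>0$, for which $\Delta(a,b)=1/a$. Let $v_j:=(e^j,0)$ and $\mu:=\frac121_Km+\frac12\sum_jw_j\delta_{v_j}$.

Since $v_j^{-1}(a,b)v_j=(a,e^{-j}b)$, the numbers $m(Kv_jK)=m(v_j^{-1}Kv_jK)$ are bounded. Also $\mu(Kv_jK)\geq w_j/2$, and $\mu(KgK)\geq1/2$ for $g\in K$. So $\HH(\mu)<\infty$. However, $\mu(Kv_j)/m(Kv_j)\geq w_je^j/2$, so $\DD(\mu)=\infty$. For this measure the Shannon-McMillan-Breiman theorem holds in probability, but fails almost surely.
\end{example}

\end{document}
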